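\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sR}{\mathfrak R}
\newcommand{\sC}{\mathfrak C}
\newcommand{\sL}{\mathfrak L}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\Lip}{\mathrm{Lip}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\numberwithin{equation}{section}

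\title[Non-uniformly hyperbolic energies over strictly ergodic subshifts]{Abundance of non-uniformly hyperbolic energies over strictly ergodic subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every finite real alphabet with at least two letters, we construct an aperiodic, minimal and uniquely ergodic subshift whose Schr\"odinger operators have a spectrum of positive Lebesgue measure. Its entropy can be taken arbitrarily small, and the same result holds for Verblunsky coefficients. Thus Simon's subshift conjecture, which Avila, Damanik and Zhang disproved for minimal subshifts, is false in the strictly ergodic class as well.

The proof builds a hierarchy of words which resemble the strongly regular words and the parabolic symbols of Berger's work on H\'enon-like maps. A Fourier estimate then shows that the parameter at which a random stable direction meets a random unstable direction has an absolutely continuous law.
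\end{abstract}
\maketitle

Let $\cA\subset\R$ be a finite set and let $X\subset\cA^\Z$ be a minimal subshift. The operators
\[(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+x_n\psi(n),\qquad x\in X,\]
on $\ell^2(\Z)$ all have the same spectrum $\Sigma(X)$. The subshift is \emph{strictly ergodic} if, in addition, it carries only one invariant probability measure. We show that this does not force $\Sigma(X)$ to be negligible.

\begin{theo}[Main]\label{main}
Let $\cA\subset\R$ be finite with at least two elements, let $U$ be an open interval which meets $\cA+(-2,2)$, and let $h>0$. There is an aperiodic, strictly ergodic subshift $X\subset\cA^\Z$, of topological entropy less than $h$, such that $\Sigma(X)\cap U$ has positive Lebesgue measure.

More precisely, there is a compact set $\cE\subset U$ of positive measure such that every $E\in\cE$ is an eigenvalue of some $H_x$, $x\in X$, with an exponentially decaying eigenfunction.
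\end{theo}

This settles, in the negative, the strictly ergodic case of Simon's subshift conjecture \cite[Conjecture 12.8.2]{Si}, which the counterexamples of \cite{ADZ} leave open. The original version, for orthogonal polynomials on the unit circle, is Corollary \ref{opuc} below.

\section*{Introduction}

\subsection{History}
Two general facts govern the spectrum of an aperiodic minimal subshift. By Johnson's theorem \cite{Jo}, it is the set of energies at which the cocycle of transfer matrices is not uniformly hyperbolic. By Kotani's theorem \cite{Ko}, the Lyapunov exponent of any ergodic measure is positive at almost every energy. So to ask whether the spectrum has positive measure is to ask whether \emph{non-uniform hyperbolicity is abundant} in this one-parameter family of cocycles.

For the classical models of quasicrystals it is not. The spectrum has measure zero for the Fibonacci potential \cite{Su} and for all Sturmian potentials \cite{BIST}. Lenz \cite{Le} related this phenomenon to uniform convergence in the multiplicative ergodic theorem. Damanik and Lenz \cite{DL06} then established it under Boshernitzan's condition, a quantitative form of unique ergodicity. Further strictly ergodic examples were found in \cite{LQ,CDFG}; see \cite{Da} for a survey of this class. Simon conjectured that the measure is zero for every aperiodic minimal subshift.

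Avila, Damanik and Zhang \cite{ADZ} disproved the conjecture, over every alphabet with at least two letters. Zhiyuan Zhang \cite{Zh} later obtained minimal counterexamples of complexity $O(n^{1+\epsilon})$. In \cite{ADZ}, an energy is kept in the spectrum by a very high power of a word which is elliptic at that energy. Different energies use different words, so the frequencies of patterns are not controlled. Under unique ergodicity, on the contrary, all long words have the same frequencies, and at almost every energy the typical ones expand exponentially. An energy can then belong to the spectrum only through an exact cancellation. Non-uniformly hyperbolic cocycles over uniquely ergodic systems are known to exist \cite{Wa}, and Young \cite{Yo} showed that they are abundant in certain smooth quasi-periodic families. To our knowledge, no abundance result was known for a cocycle taking finitely many values over a strictly ergodic subshift.

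For H\'enon-like maps, the abundance of non-uniform hyperbolicity is the theorem of Benedicks and Carleson \cite{BC}. Berger \cite{Be} recast it in a combinatorial language which extends Yoccoz's puzzles. Each return to the critical region becomes a new \emph{parabolic symbol}. Its action is extended artificially, so that it operates on the same space as the simple symbols. In a \emph{strongly regular} word these symbols take up a small fraction of the time. The good parameters are described by tangencies between stable and unstable manifolds coded by such words, and they have positive measure because the discarded gaps are thin. We borrow this vocabulary, and we too handle rare critical returns by discarding thin gaps.

\subsection{Current developments}
We work with a finite set $\cA$ and real analytic maps $A_a\colon U\to\SL$, $a\in\cA$, on an open interval $U$. For a word $w=a_1\cdots a_n$ put $A_w=A_{a_n}\cdots A_{a_1}$ and $|w|=n$. For $x\in\cA^\Z$ and $n\ge0$ put $A^n_x=A_{x_0\cdots x_{n-1}}$ and $A_x^{-n}=A_{x_{-n}\cdots x_{-1}}^{-1}$. We make two assumptions.
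\begin{itemize}
\item[(M)] For $|w|\ge2$ and $v\ne0$, the argument of $A_w(t)v$ has a positive derivative in $t$.
\item[(D)] For some $t_0\in U$, the matrices $A_w(t_0)$ are dense in $\SL$.
\end{itemize}

\medskip\noindent\textbf{Abundance.} The general form of our result is the following.

\begin{theo}\label{general}
Assume \textup{(M)} and \textup{(D)}, and let $h>0$. There are an aperiodic, strictly ergodic subshift $X\subset\cA^\Z$, of entropy less than $h$ and in which every letter occurs, and a compact set $\cE\subset U$ of positive Lebesgue measure, with the following property. For each $t\in\cE$ there are $x\in X$ and $v\neq 0$ such that
\[\limsup_{|n|\to\infty}\frac1{|n|}\log\|A^n_x(t)v\|<0.\]
\end{theo}

At such a parameter the cocycle is not uniformly hyperbolic. Its Lyapunov exponent is nevertheless positive, since over a uniquely ergodic system the exponent bounds the growth rate along every orbit \cite{Fu}.

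\medskip\noindent\textbf{Orthogonal polynomials.} For a minimal subshift of Verblunsky coefficients, the associated measures on the unit circle have a common essential support. It is the set of points at which the Szeg\H o cocycle is not uniformly hyperbolic \cite{DL07,DFLY}.

\begin{coro}\label{opuc}
Over every finite subset of the open unit disk with at least two elements, there is an aperiodic, strictly ergodic subshift, of arbitrarily small entropy, whose essential support has positive Lebesgue measure.
\end{coro}

\subsection{Open questions}
We obtain a positive measure by discarding infinitely many small intervals, and our eigenfunctions belong to special points of $X$. The following questions are not answered here.

\begin{ques} Can the spectrum of an aperiodic, strictly ergodic subshift contain an interval?\end{ques}

\begin{ques} Can its density of states have an absolutely continuous component? Can almost every $H_x$ have pure point spectrum?\end{ques}

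\subsection{Sketch of proof}
Part 1 sets up the objects. By (D) we find $N$ words, the \emph{simple symbols}, whose stable and unstable directions form two Cantor sets of dimension close to $1$. We put a \emph{critical word} between a random past and a random future. There is then exactly one parameter $\tau$ at which the unstable direction of the past is sent to the stable direction of the future.

Minimality forces each central segment of such a sequence to recur, also in the half-lines which were meant to be hyperbolic. This is the counterpart of the returns of the critical orbit. We gather these segments into a parabolic symbol. Outside a few small gaps in the parameter interval, this symbol is as hyperbolic as a simple one, and across the gaps we extend it artificially. We then arrange the symbols in words with exactly prescribed frequencies, a device which goes back to Grillenberger \cite{Gr}.

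Part 2 shows that the resulting subshift is strictly ergodic, and that $\tau$ avoids all the gaps with positive probability.

Part 3 contains the analysis, and does not use the construction of the subshift. Its main point is that the law of $\tau$ is absolutely continuous. At small scales this law looks like a convolution of two measures of dimension close to $1$. One of them has a power Fourier decay, with an exponent which does not degenerate as the dimension tends to $1$; here we adapt Kaufman's argument for continued fractions \cite{Ka,QR}. That Fourier decay of one factor and nearly full dimension of the other give absolute continuity is an idea of Shmerkin \cite{Sh}.

\part{Strong regularity}

\section{Pieces and operations}

\subsection{Initial settings}
We fix a small absolute constant $\epsilon>0$; how small is decided at the end of \S\ref{secac}. We then fix an integer $N$ with $N^\epsilon\ge300$, and an integer $\ell\ge2$ with $\log(N+1)<h\ell$. Put $I=[-\frac12,\frac12]$.

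A matrix $M\in\SL$ with $M_{11}\neq0$ is determined up to sign by its \emph{coordinates}
\[p=\frac{M_{21}}{M_{11}},\quad q=\frac{M_{12}}{M_{11}},\quad \kappa=\frac1{M_{11}^2},\qquad\text{since}\quad M=M_{11}\begin{pmatrix}1&q\\p&pq+\kappa\end{pmatrix}.\]
It acts on the slopes of columns and of rows by the maps
\[\phi^-(y)=p+\frac{\kappa y}{1+qy}\qquad\text{and}\qquad\phi^+(y)=q+\frac{\kappa y}{1+py}.\]
Indeed,
\begin{equation}\label{action}
M\binom1y=M_{11}(1+qy)\binom1{\phi^-(y)},\qquad (1,y)\,M=M_{11}(1+py)\,\big(1,\phi^+(y)\big).
\end{equation}

\subsection{Pieces}
Let $J$ be a compact interval and let $K,K'>0$; they will be given by Proposition \ref{initial}. Let $\cY$ be the set of $C^1$ functions $y\colon J\to\R$ such that
\[\sup|y|\le\tfrac12,\qquad\sup|y'|\le K,\qquad\Lip(y')\le K'.\]
This set is closed under uniform limits. Let $\cY^\circ$ be its subset on which the three inequalities are strict.

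\begin{defi}[Piece]
A \emph{piece of order $n$} is a triple of $C^2$ functions $p,q\colon J\to I$ and $\kappa\colon J\to(0,\infty)$ whose associated maps $\phi^\pm_t$ satisfy, for both signs:
\begin{itemize}
\item[(P1)] $N^{-(1+\epsilon)n}<(\phi_t^\pm)'(y)<N^{-n}$ for all $t\in J$ and $y\in I$;
\item[(P2)] for every $y\in\cY$, the function $t\mapsto\phi^\pm_t(y(t))$ belongs to $\cY^\circ$.
\end{itemize}
\end{defi}

In particular $\phi^\pm_t(I)\subset I$. A piece defines a family of matrices, up to sign. The \emph{$\star$-product} of two pieces with matrices $M_1$ and $M_2$ is the triple of coordinates of $M_2M_1$. It is well defined because $1+q_2p_1\ne0$. Its maps are
\[\phi^+=\phi_1^+\circ\phi_2^+\qquad\text{and}\qquad\phi^-=\phi_2^-\circ\phi_1^-.\]
Hence it is a piece, and the orders add.

\subsection{Simple symbols and the critical word}
The next proposition is proved in \S\ref{secmotion}.

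\begin{prop}\label{initial}
There are a compact interval $J\subset U$ with non-empty interior, constants $K,K'$, an analytic map $B\colon J\to\SL$, and words $\fs_0,\dots,\fs_{N-1},\fc$ over $\cA$, each of length at least $\ell$ and containing every letter, such that the matrices $M_w:=B^{-1}A_wB$ have the following properties.
\begin{itemize}
\item[(a)] The coordinates of each $M_{\fs_i}$ form a piece of order $1$. For each $t\in J$ and each sign, the $N$ intervals $\phi^\pm_{\fs_i,t}(I)$ are at mutual distances at least $N^{-1-\epsilon}$.
\item[(b)] For some positive analytic function $g$, the function
\[G(t,y,z):=g(t)\,(1,y)\,M_\fc(t)\binom1z\]
has partial derivatives $\partial_yG$ and $\partial_zG$ which do not vanish on $J\times I\times I$. Moreover there is $c_0>0$ such that, for all $y,z\in\cY$, the function $t\mapsto G(t,y(t),z(t))$ has a zero in $J$, and its derivative has modulus at least $c_0$ on $J$.
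\end{itemize}
\end{prop}

We fix these \emph{initial data}, and a number $\Lambda>\max_i|\fs_i|$. We call the $\fs_i$ the \emph{simple symbols} and $\fc$ the \emph{critical word}. A word $w$ over $\cA$ is \emph{realized} by a piece on a set $J'\subset J$ if $M_w(t)$ is the matrix of this piece, up to sign, for all $t\in J'$.

\subsection{Parabolic product}
Call \emph{elementary} a finite union of non-degenerate compact subintervals of $J$. The following operation turns an arbitrary word into a piece, at the cost of a few gaps. It is also proved in \S\ref{secmotion}.

\begin{prop}\label{parabolic}
Let $u$ and $F$ be words over $\cA$ of length at least $2$. Assume that $u$ is realized on an elementary set $J'$ by a piece of order $n$. Then there is a finite set $Z\subset J'$ with the following property. For every elementary set $J''\subset J'\setminus Z$ and every large enough $m$, the word $u^mFu^m$ is realized on $J''$ by a piece of order $2mn$.
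\end{prop}

This piece is defined on the whole of $J$. Outside $J''$ it is unrelated to the cocycle, like the artificial part of Berger's extended curves.

\section{Symbolic formalism and strongly regular subshifts}

\subsection{Strongly regular sequences}\label{secSR}
Consider an alphabet of \emph{symbols} which contains the simple ones, and in which each symbol carries a piece. A word $\fw$ in these symbols carries the $\star$-product of the pieces of its symbols. We denote its maps by $\phi^\pm_{\fw,t}$.

\begin{defi}[Strongly regular sequence]
A sequence $(\sL_j)_{j\ge1}$ of finite sets of words in the symbols is \emph{strongly regular} if the following conditions hold.
\begin{itemize}
\item[$(SR_1)$] The words of $\sL_j$ have the same number of symbols, and the same non-simple symbols at the same places. In particular they have a common order $o_j$.
\item[$(SR_2)$] $\#\sL_j\ge N^{(1-\epsilon)o_j}$.
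\item[$(SR_3)$] The sums $\sigma_j=o_1+\dots+o_j$ satisfy $\sigma_1=1$, $\sigma_{j+1}\le2\sigma_j$ and $\sigma_{j+1}/\sigma_j\to1$.
\end{itemize}
\end{defi}

These conditions are purely combinatorial. The second one implies that the non-simple symbols account for at most a fraction $\epsilon$ of the order of a word. We put $\sigma_0=0$.

Let $\fw_j$, $j\in\Z\setminus\{0\}$, be independent random words, with $\fw_j$ uniformly distributed in $\sL_{|j|}$. For $j\ge0$ put
\[Q_j(t)=\lim_{l\to\infty}\phi^+_{\fw_{j+1}\cdots\fw_l,t}(0),\qquad P_j(t)=\lim_{l\to\infty}\phi^-_{\fw_{-l}\cdots\fw_{-j-1},t}(0).\]
The limits are uniform by (P1), and they belong to $\cY$ by (P2). Write $Q=Q_0$ and $P=P_0$. By Proposition \ref{initial}(b), the function
\[H(t)=G\big(t,Q(t),P(t)\big)\]
has exactly one zero $\tau\in J$, which depends continuously on $(\fw_j)_j$. We call it the \emph{tangency parameter}, and we denote its law by $\rho$. The following theorem is proved in \S\ref{secac}.

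\begin{theo}[Distribution of the tangency parameter]\label{ac}
There is a constant $C_0$, depending only on the initial data, such that for every strongly regular sequence:
\begin{itemize}
\item[(a)] $\rho(Y)\le C_0|Y|^{1/3}$ for every interval $Y$;
\item[(b)] $\rho$ is absolutely continuous.
\end{itemize}
\end{theo}

\subsection{The combinatorial rules}\label{secrules}
From now on each symbol is spelled by a word over $\cA$. The \emph{length} of a word in the symbols is the length of its spelling.

We define by induction an elementary set $J_k$, a finite set $\sR_k$ of \emph{regular words} in the symbols, and a finite set $\sC_k$ of \emph{critical words} over $\cA$. The following will hold at every step.
\begin{itemize}
\item[$(*)$] The words of $\sR_k$ satisfy $(SR_1)$, with a common order $n_k$, and $\#\sR_k>N^{(1-\epsilon)n_k}$. Each of them has length less than $\Lambda n_k$, and is realized on $J_k$ by its piece.
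\end{itemize}
We start with $J_0=J$, $\sR_0=\{\fs_0,\dots,\fs_{N-1}\}$ and $\sC_0=\{\fc\}$. To pass from $k$ to $k+1$ we make three choices, in the following order.

\medskip\noindent\textbf{The parabolic symbol.} Let $F$ be the concatenation of all the words of $\sC_k$, and let $u$ be the spelling of some word of $\sR_k$. Apply Proposition \ref{parabolic} with $J'=J_k$. Cover the finite set $Z$ by finitely many open intervals $Y$, the \emph{gaps of level $k+1$}, such that
\begin{equation}\label{gaps}
C_0\sum_Y|Y|^{1/3}\le4^{-k-1},
\end{equation}
and such that $J_{k+1}:=J_k\setminus\bigcup Y$ is elementary. For $m$ large, the word $u^mFu^m$ is realized on $J_{k+1}$ by a piece of order $2mn_k$, and its length is less than $2m\Lambda n_k$. We create a new symbol $\fp_{k+1}$ with this spelling and this piece.

\medskip\noindent\textbf{The regular words.} Let $\sR_{k+1}$ consist of all the words
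\[\fv_1\cdots\fv_{e\#\sR_k}\,\fp_{k+1},\qquad\fv_i\in\sR_k,\]
in which each element of $\sR_k$ appears exactly $e$ times among the $\fv_i$. As $e\to\infty$, Stirling's formula gives $\log\#\sR_{k+1}\sim e\,\#\sR_k\log\#\sR_k$, while $n_{k+1}\sim e\,\#\sR_k\,n_k$. So $(*)$ holds at step $k+1$ when $e$ is large. We also take $e$ so large that the last symbol accounts for at most a fraction $1/(k+1)$ of the length of each word.

\medskip\noindent\textbf{The critical words.} Let $\sC_{k+1}$ consist of the spellings of all the words
\[\fv_{-d_k}\cdots\fv_{-1}\,c\,\fv_1\cdots\fv_{d_k},\qquad\fv_i\in\sR_k,\quad c\in\sC_k.\]
We take $d_k$ so large that $d_kn_k\ge(k+1)n_{k+1}$, and that the central word $c$ accounts for at most a fraction $1/(k+1)$ of the length.

\begin{defi}[The subshift]
Let $X\subset\cA^\Z$ be the set of sequences each of whose finite subwords occurs in the spelling of a word of $\bigcup_k\sR_k$.
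\end{defi}

Put $\sL_j=\sR_k$ for $d_0+\dots+d_{k-1}<j\le d_0+\dots+d_k$. This sequence is strongly regular: $(SR_1)$ and $(SR_2)$ follow from $(*)$, and $(SR_3)$ follows from the choice of $d_k$. For every choice of $\fw_j\in\sL_{|j|}$, the sequence
\begin{equation}\label{point}
x=\cdots\fw_{-2}\,\fw_{-1}\,\fc\,\fw_1\,\fw_2\cdots
\end{equation}
belongs to $X$. Indeed it is the limit of its central segments, the $k$-th of which lies in $\sC_k$ and therefore occurs in $\fp_{k+1}$.

\part{Properties of strongly regular subshifts}

\section{Strict ergodicity}

In this section all words are identified with their spellings.

\begin{prop}\label{strict}
The subshift $X$ is minimal and uniquely ergodic, and its topological entropy is less than $h$.
\end{prop}

\begin{proof}
Put $W_k=\sR_k\cup\sC_k$. The minimal length $\ell_k$ of a word of $W_k$ tends to infinity. By construction, each word of $W_{k+1}$ is a concatenation of words of $W_k$, and each word of $\sR_k$ occurs in each word of $\sR_{k+1}$. Consequently:
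\begin{equation}\label{parse}
\text{for every $k$, each word of $X$ occurs in a concatenation of words of $W_k$.}
\end{equation}

\emph{Minimality.} A word of $X$ occurs in a word of some $\sR_k$, hence in every word of $\sR_{k+1}$, hence in every word of $W_{k+2}$. By \eqref{parse}, it occurs with bounded gaps in every point of $X$.

\emph{Unique ergodicity.} Fix a word $v$, and let $f(w)$ be the number of occurrences of $v$ in $w$, divided by $|w|$. If $w$ is a concatenation of words of length at least $\ell_k$, then $f(w)$ differs by at most $|v|/\ell_k$ from the mean of $f$ over these words, weighted by their lengths.

For $k\ge1$, the words of $\sR_k$ are concatenations of the same words of $W_{k-1}$, taken in different orders. So there is a number $f_k$ such that $|f-f_k|\le|v|/\ell_{k-1}$ on $\sR_k$. A word of $W_{k+1}$ is made of words of $\sR_k$, except for a fraction at most $1/(k+1)$ of its length. So $|f-f_k|\le\eta_k$ on $W_{k+1}$, for a sequence $\eta_k\to0$. By \eqref{parse}, every sufficiently long word $w$ of $X$ satisfies
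\[|f(w)-f_k|\le\eta_k+|v|/\ell_{k+1}+1/k.\]
As $k$ is arbitrary, the frequency of $v$ converges uniformly on $X$. This holds for every $v$, so $X$ is uniquely ergodic.

\emph{Entropy.} The set $W_0$ has $N+1$ words, each of length at least $\ell$. By \eqref{parse}, the entropy is at most $\ell^{-1}\log(N+1)<h$.
\end{proof}

\section{Proof of the abundance: the parameter selection}

\subsection{Proof of Theorem \ref{general}}
Let $\tau$ be the tangency parameter of the sequence $(\sL_j)_j$ of \S\ref{secrules}. Let $\cE$ be the set of its values which lie in $\bigcap_kJ_k$. This set is compact. By Theorem \ref{ac}(a) and \eqref{gaps},
\[\rho(\cE)\ge1-\sum_{k\ge1}4^{-k}=\frac23.\]
By Theorem \ref{ac}(b), the set $\cE$ has positive Lebesgue measure.

Fix $t\in\cE$, and choose words $(\fw_j)_j$ for which $\tau=t$. Let $x\in X$ be given by \eqref{point}, with the origin at the first letter of $\fc$. Since $t$ lies in no gap, every $\fw_j$ is realized at $t$ by its piece. All functions below are evaluated at $t$. We claim that $v=B\binom1P$ has the required decay.

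Let $M$ be the matrix of $\fw_{-j}\cdots\fw_{-1}$ and let $(p,q,\kappa)$ be its coordinates. We have $P=\phi^-(P_j)$, so by \eqref{action} the vector
\[M^{-1}\binom1P=\frac1{M_{11}(1+qP_j)}\binom1{P_j}\]
has norm at most $2\sqrt\kappa\le2N^{-\sigma_j/2}$.

The equality $H(t)=0$ says that $M_\fc\binom1P$ is a multiple of $\binom{-Q}1$. Now let $M$ be the matrix of $\fw_1\cdots\fw_j$, with coordinates $(p,q,\kappa)$. As $Q=\phi^+(Q_j)$, we have $|Q-q|\le\frac23\kappa$. So the vector
\[M\binom{-Q}1=M_{11}\binom{q-Q}{p(q-Q)+\kappa}\]
also has norm at most $2\sqrt\kappa\le2N^{-\sigma_j/2}$.

Thus $\|A_x^nv\|=O(N^{-\sigma_j/2})$ when $n$ is the outer end of $\fw_j$ or of $\fw_{-j}$. The next word has length at most $\Lambda(\sigma_{j+1}-\sigma_j)=o(\sigma_j)$, so along it the norm grows by at most $e^{o(\sigma_j)}$. Its sites satisfy $|n|\le|\fc|+\Lambda\sigma_{j+1}$. Therefore
\[\limsup_{|n|\to\infty}\frac1{|n|}\log\|A^n_xv\|\le-\frac{\log N}{2\Lambda}<0.\]

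The iterates of one matrix cannot contract a non-zero vector in both directions of time. Hence $x$ is not periodic, and the minimal subshift $X$ is aperiodic. Every letter occurs in $\fc$. Together with Proposition \ref{strict}, this proves the theorem. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{opuc}}
We verify (D) with the following standard fact.

\begin{lemm}\label{dense}
Let $A,A'\in\SL$. Assume that $A$ is conjugate to a rotation by an irrational multiple of $\pi$, and that the powers of $A'A^{-1}$ are unbounded. Then $A$ and $A'$ generate a dense semigroup.
\end{lemm}

\begin{proof}
After a conjugation, the closure of the semigroup contains all rotations $R_\theta$, and it contains a matrix of norm greater than $1$. By the polar decomposition, it contains every matrix which has the same norm as one of its elements. In particular it contains a diagonal matrix $D$ with $\|D\|>1$. As $\theta$ varies, the norm of $D^nR_\theta D^n$ takes every value in $[1,\|D\|^{2n}]$.
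\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t=-E$ as the parameter, and
\[A_a=\begin{pmatrix}E-a&-1\\1&0\end{pmatrix}.\]
For a word $w$ of length $n$, the determinant $\det(A_wv,\partial_tA_wv)$ is the sum of the squares of the first coordinates of $v$ and of its first $n-1$ images. Two consecutive terms cannot both vanish, so (M) holds. Choose $a\in\cA$ and $E_0=a+2\cos\theta\in U$ with $\theta/\pi$ irrational. For $a'\ne a$, the matrix $A_{a'}A_a^{-1}$ is unipotent and different from the identity. So (D) holds by Lemma \ref{dense}. The vectors $A_x^nv$ given by Theorem \ref{general} form an exponentially decaying solution of $H_x\psi=E\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{opuc}]
The Szeg\H o matrix of a coefficient $\alpha$ at the point $z=e^{2it}$, divided by $e^{it}$, is
\[\frac1{\sqrt{1-|\alpha|^2}}\begin{pmatrix}1&-\bar\alpha\\-\alpha&1\end{pmatrix}\begin{pmatrix}e^{it}&0\\0&e^{-it}\end{pmatrix}.\]
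A fixed unitary conjugation turns it into $A_\alpha(t)=S_\alpha R_t\in\SL$, where the $S_\alpha$ are distinct positive symmetric matrices. So (M) holds. The trace of $A_\alpha(t)$ is $2(1-|\alpha|^2)^{-1/2}\cos t$, so this matrix is conjugate to an irrational rotation for a suitable $t$. For $\alpha'\neq\alpha$, the matrix $A_{\alpha'}A_\alpha^{-1}=S_{\alpha'}S_\alpha^{-1}$ is hyperbolic. So (D) holds. Theorem \ref{general} gives a set of positive measure of points $z$ at which the cocycle is not uniformly hyperbolic.
\end{proof}

\part{Analytic bounds}

\section{Parameter dependence of the pieces}\label{secmotion}

\subsection{Motion of the stable and unstable directions}

\begin{lemm}\label{monotone}
Let $u$ and $F$ be words of length at least $2$. Assume that $A_u(t)$ is hyperbolic for $t$ in some interval, with unstable and stable directions $\theta^+(t),\theta^-(t)\in\R/\pi\Z$. Let $\theta_F(t)$ be the image of $\theta^+(t)$ by $A_F(t)$. Then
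\[(\theta_F-\theta^-)'\ge-(\theta^-)'>0.\]
\end{lemm}

\begin{proof}
Let $\gamma_w(t,\theta)$ be the action of $A_w(t)$ on directions. We have $\partial_\theta\gamma_w>0$, and $\partial_t\gamma_w>0$ by (M). Differentiating $\gamma_u(t,\theta^\pm)=\theta^\pm$ gives
\[(1-\partial_\theta\gamma_u)\,(\theta^\pm)'=\partial_t\gamma_u.\]
Here $\partial_\theta\gamma_u$ is less than $1$ at $\theta^+$ and greater than $1$ at $\theta^-$. So $(\theta^+)'>0>(\theta^-)'$. Finally $\theta_F'=\partial_t\gamma_F+\partial_\theta\gamma_F\cdot(\theta^+)'>0$.
\end{proof}

\subsection{Proof of Proposition \ref{initial}}
Assumption (D) still holds for the words which begin with a given word. So we may take all the words below to have length at least $\ell$ and to contain every letter.

\emph{The simple symbols.} Choose $\fs_0$ such that $A_{\fs_0}(t_0)$ is very close to the diagonal matrix with entries $10\sqrt N$ and $1/(10\sqrt N)$. For $t$ near $t_0$, let $B(t)\in\SL$ depend analytically on $t$ and have as columns an unstable and a stable eigenvector of $A_{\fs_0}(t)$. Then $M_{\fs_0}$ has coordinates $(0,0,\kappa_0(t))$. Next choose $\fs_1,\dots,\fs_{N-1}$, and then a compact neighborhood $\hat J$ of $t_0$, such that for $0\le i<N$ and $t\in\hat J$ each coordinate of $M_{\fs_i}(t)$ is within $1/(200N)$ of the corresponding entry of
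\[\Big(\frac i{5N},\ \frac i{5N},\ \frac1{100N}\Big).\]
On $I$ the denominators of $\phi^\pm_{\fs_i,t}$ lie in $[\frac78,\frac98]$. So the derivatives of these maps lie strictly between $1/(300N)$ and $1/N$, and their images are within $1/(50N)$ of $i/(5N)$. As $N^\epsilon\ge300$, this gives (P1) and the separation in (a).

Let $C_1$ bound the first and second partial derivatives of the maps $(t,y)\mapsto\phi^\pm_{\fs_i,t}(y)$ on $\hat J\times I$. If $y\in\cY$, then $z(t)=\phi^\pm_{\fs_i,t}(y(t))$ satisfies
\[|z'|\le C_1+\tfrac12K,\qquad\Lip(z')\le C_1(1+K)^2+\tfrac12K'.\]
So (P2) holds on every subinterval $J$ of $\hat J$, with $K=3C_1$ and $K'=3C_1(1+K)^2$.

\emph{The critical word.} Apply Lemma \ref{monotone} with $u=\fs_0$. The lower bound which it gives on $\hat J$ does not depend on $F$. By (D) we can choose $F$ so that $\theta_F(t_0)$ is as close as we wish to $\theta^-(t_0)$. Then $\theta_F=\theta^-$ at some interior point $t_1$ of $\hat J$.

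Put $S=M_F$. The entry $S_{11}$ is the determinant of the image by $A_F$ of the first column of $B$, and of the second column of $B$. By Lemma \ref{monotone} it has a simple zero at $t_1$, and $S_{12}S_{21}=-1$ at this point. Let $J\subset\hat J$ be a compact interval centered at $t_1$ on which $S_{11}'$, $S_{12}$ and $S_{21}$ do not vanish. Put $\fc=\fs_0^mF\fs_0^m$ and $g=\kappa_0^m$. Then
\[G(t,y,z)=S_{11}+g\,(S_{21}y+S_{12}z)+g^2S_{22}\,yz.\]
As $m\to\infty$, the function $g$ tends to $0$ in $C^1(J)$. So $G(t,y(t),z(t))$ tends to $S_{11}$ in $C^1(J)$, uniformly in $y,z\in\cY$. Also $\partial_yG/g$ and $\partial_zG/g$ tend to $S_{21}$ and $S_{12}$. Thus (b) holds for $m$ large. \qed

\subsection{Proof of Proposition \ref{parabolic}}
Let $\phi^\pm_t$ be the maps of the piece which realizes $u$ on $J'$. Let $\bar p(t)$ and $\bar q(t)$ be the fixed points in $I$ of $\phi^-_t$ and $\phi^+_t$. They are $C^2$ functions on $J$. They belong to $\cY$, as uniform limits of the iterates of $0$, and so they belong to $\cY^\circ$ by (P2). The two fixed points have the same multiplier $\lambda=\mu^{-2}$, where $\mu$ is the expanding eigenvalue of the matrix of the piece. By (P1),
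\begin{equation}\label{mult}
N^{-(1+\epsilon)n}<\lambda<N^{-n}\quad\text{on the compact interval }J.
\end{equation}

On $J'$ put $D=(1,\bar q)\,M_F\binom1{\bar p}$. This function vanishes exactly where $A_F$ sends the unstable direction of $A_u$ to its stable direction. By Lemma \ref{monotone}, its zero set $Z$ is finite.

Let $J''\subset J'\setminus Z$ be elementary. On $J''$ we have, up to sign,
\[\mu^{-m}M_u^m=\Pi+\lambda^m(\mathrm{Id}-\Pi),\qquad\text{where }\Pi=\frac1{1+\bar p\bar q}\binom1{\bar p}(1,\bar q).\]
Therefore, as $m\to\infty$,
\[\mu^{-2m}M_u^mM_FM_u^m\longrightarrow\frac D{(1+\bar p\bar q)^2}\begin{pmatrix}1&\bar q\\ \bar p&\bar p\bar q\end{pmatrix}\quad\text{in }C^2(J'').\]
So for $m$ large the coordinates of $M_{u^mFu^m}$ on $J''$ have the form
\[p=\bar p+a_m,\qquad q=\bar q+b_m,\qquad\kappa=\lambda^{2m}e^{c_m},\]
where $a_m$ and $b_m$ tend to $0$, and $c_m$ stays bounded, in $C^2(J'')$. Extend $a_m,b_m,c_m$ to $J$ by a bounded linear operator from $C^2(J'')$ to $C^2(J)$, and define $(p,q,\kappa)$ on $J$ by the same formulas.

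On $J\times I$, the derivatives of the two new maps are within a bounded factor of $\lambda^{2m}$. By \eqref{mult}, they satisfy (P1) with order $2mn$ when $m$ is large. Moreover $\kappa\to0$ in $C^2(J)$. So for $y\in\cY$ the functions $p+\kappa y/(1+qy)$ and $q+\kappa y/(1+py)$ tend to $\bar p$ and $\bar q$ in the $C^{1+\Lip}$ norm, uniformly in $y$. Since $\bar p,\bar q\in\cY^\circ$, property (P2) holds for $m$ large. \qed

\section{Distribution of the tangency parameter}\label{secac}

We prove Theorem \ref{ac}, with the notation of \S\ref{secSR}. The letter $C$ denotes constants which depend only on the initial data. For all $y,z\in\cY$, the derivative of $t\mapsto G(t,y(t),z(t))$ is bounded by $C$ and is $C$-Lipschitz.

\subsection{Non-concentration}

\begin{lemm}\label{count}
Let $0\le j<l$ and $n=\sigma_l-\sigma_j$. Let $\fv$ be uniformly distributed in $\sL_{j+1}\cdots\sL_l$, or in $\sL_l\cdots\sL_{j+1}$. For every $t\in J$, either sign, and every interval $Y$,
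\[\PP\big(\phi^\pm_{\fv,t}(I)\cap Y\ne\emptyset\big)\le N^{2\epsilon n}\big(|Y|+N^{-n}\big).\]
\end{lemm}

\begin{proof}
By $(SR_1)$, two distinct values of $\fv$ differ only in simple symbols. Consider the first difference if the sign is $+$, and the last one if the sign is $-$. The two images of $I$ are contained in the images of two distinct simple intervals by a common map, of order at most $n-1$. By Proposition \ref{initial}(a) and (P1), their distance is at least $N^{-(1+\epsilon)n}$. So at most $1+|Y|N^{(1+\epsilon)n}$ values of $\fv$ have an image which meets $Y$. By $(SR_2)$, each value has probability at most $N^{-(1-\epsilon)n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}(a)]
We may assume that $Y\subset J$ and $0<|Y|\le1/N$. Fix $t\in Y$, and condition on the words of negative index. If $\tau\in Y$, then $|H(t)|\le C|Y|$. The function $G$ is affine in $y$, with a slope bounded away from $0$. So $Q(t)$ lies in a fixed interval of length $C|Y|$.

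Let $l\ge1$ be maximal such that $N^{-\sigma_l}\ge|Y|$. By $(SR_3)$ we have $N^{-\sigma_l}\le|Y|^{1/2}$. Since $Q(t)\in\phi^+_{\fw_1\cdots\fw_l,t}(I)$, Lemma \ref{count} gives
\[\rho(Y)\le CN^{-(1-2\epsilon)\sigma_l}\le C|Y|^{1/3}.\qedhere\]
\end{proof}

\subsection{An oscillatory integral}

\begin{lemm}\label{vdc}
Let $\phi(z)=q+\kappa z/(1+pz)$ and $\tilde\phi(z)=\tilde q+\tilde\kappa z/(1+\tilde pz)$, with $p,\tilde p\in I$ and $\kappa,\tilde\kappa>0$. For every $\zeta\in\R$,
\[\Big|\int_Ie^{i\zeta(\phi(z)-\tilde\phi(z))}\,dz\Big|\le C\,\big(|\zeta|\,\kappa\,|p-\tilde p|\big)^{-1/2}.\]
\end{lemm}

\begin{proof}
We have
\[\phi'-\tilde\phi'=\Big(\frac{\sqrt\kappa}{1+pz}+\frac{\sqrt{\tilde\kappa}}{1+\tilde pz}\Big)\frac{a+bz}{(1+pz)(1+\tilde pz)},\]
with $a=\sqrt\kappa-\sqrt{\tilde\kappa}$ and $b=\sqrt\kappa\,\tilde p-\sqrt{\tilde\kappa}\,p$. As $b-pa=\sqrt\kappa\,(\tilde p-p)$, we get $|a|+|b|\ge\sqrt\kappa\,|p-\tilde p|$.

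Let $0<\eta\le1$. On $I$ minus an interval of length $2\eta$ we have $|a+bz|\ge\frac\eta4(|a|+|b|)$, and so
\[|\phi'-\tilde\phi'|\ge C^{-1}\eta\,\kappa\,|p-\tilde p|.\]
The function $\phi'-\tilde\phi'$ is rational of degree at most $4$, so it has a bounded number of intervals of monotonicity. Integration by parts on each of them bounds the integral by $2\eta+C/(\eta\,|\zeta|\,\kappa\,|p-\tilde p|)$. Take $\eta=(|\zeta|\kappa|p-\tilde p|)^{-1/2}$; if this number exceeds $1$, the lemma is trivial.
\end{proof}

\subsection{Reduction to a convolution}
Let $\chi$ be a smooth probability density supported in $[-1,1]$, and put $\chi_r(t)=r^{-1}\chi(t/r)$. For a large integer $T$ put
\[r=N^{-T}\qquad\text{and}\qquad\Delta=\chi_r-\chi_{Nr}.\]
We write $a\lessapprox b$ if $a\le r^{-c\epsilon}b$ for all large $T$, where $c$ is a numerical constant, independent of $\epsilon$ and of $N$. We write $a\approx b$ if $a\lessapprox b\lessapprox a$. We are going to prove that
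\begin{equation}\label{goal}
\|\Delta*\rho\|_{L^1}\lessapprox r^{1/128}.
\end{equation}

By $(SR_3)$ there are indices $j_1<j_2<j_3<j_4$ such that $\sigma_{j_1},\sigma_{j_2},\sigma_{j_3},\sigma_{j_4}$ are equal, up to $o(T)$, to
\[\tfrac34T,\qquad\tfrac{13}{16}T,\qquad\tfrac78T,\qquad T.\]
From now on we condition on the words
\[\fu=\fw_1\cdots\fw_{j_1}\qquad\text{and}\qquad\fu'=\fw_{-j_1}\cdots\fw_{-1}.\]
Let $\rho_*$ be the conditional law of $\tau$. It suffices to prove \eqref{goal} for $\rho_*$, uniformly in $\fu$ and $\fu'$.

Put $Q_*(t)=\phi^+_{\fu,t}(0)$, $P_*(t)=\phi^-_{\fu',t}(0)$ and $H_*=G(\cdot,Q_*,P_*)$. Let $t_*$ be the zero of $H_*$. With $\delta=N^{-\sigma_{j_1}}\approx r^{3/4}$, property (P1) gives $|Q-Q_*|\le\delta$ and $|P-P_*|\le\delta$ on $J$. So $D=H-H_*$ satisfies $|D|\le C\delta$, and $|\tau-t_*|\le C\delta$. As $D'$ is $C$-Lipschitz, comparing it with a difference quotient of step $\sqrt\delta$ gives $|D'|\le C\sqrt\delta$. Hence
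\[0=H_*(\tau)+D(\tau)=H_*'(t_*)(\tau-t_*)+D(t_*)+O(\delta^{3/2}).\]
Expanding $G$ to the first order in $(y,z)$, we obtain $\tau=\tilde\tau+O(\delta^{3/2})$, where
\[\tilde\tau=t_*+\alpha\big(Q(t_*)-Q_*(t_*)\big)+\beta\big(P(t_*)-P_*(t_*)\big).\]
The numbers $\alpha$ and $\beta$ depend only on $\fu$ and $\fu'$. By Proposition \ref{initial}(b), their moduli lie between $C^{-1}$ and $C$.

Let $\tilde\rho$ be the law of $\tilde\tau$. Since $\|\Delta'\|_{L^1}\le C/r$,
\begin{equation}\label{linear}
\|\Delta*(\rho_*-\tilde\rho)\|_{L^1}\le C\delta^{3/2}/r\lessapprox r^{1/8}.
\end{equation}
The variables $\alpha Q(t_*)$ and $\beta P(t_*)$ are independent. So $\tilde\rho$ is a translate of $\nu^+*\nu^-$, where $\nu^+$ and $\nu^-$ are their conditional laws. In the rest of the proof the parameter is frozen at $t_*$, and we omit it.

\subsection{Fourier decay}
Put $\hat\nu(\xi)=\int e^{-i\xi y}\,d\nu(y)$, and $s=r|\xi|$.

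\begin{lemm}\label{decay}
Uniformly in $\xi\ne0$, we have $|\hat\nu^+(\xi)|^2\lessapprox(1+s)(1+s^{-1/4})\,r^{1/64}$.
\end{lemm}

\begin{proof}
Put $\fv=\fw_{j_1+1}\cdots\fw_{j_3}$ and $\zeta=-\alpha\xi$. We have $Q=\phi^+_{\fu\fv}(Q_{j_3})$, and $Q_{j_3}$ is independent of $\fv$. Therefore
\[\hat\nu^+(\xi)=\EE f(Q_{j_3}),\qquad\text{where }f(z)=\EE_\fv\,e^{i\zeta\phi^+_{\fu\fv}(z)},\quad z\in I.\]
By (P1), the derivative of $\phi^+_{\fu\fv}$ is $\approx r^{7/8}$. So $|f|\le1$ and $|f'|\lessapprox s\,r^{-1/8}$.

Cut $I$ into equal intervals $Y$ of length between $r^{1/8}$ and $2r^{1/8}$. By Lemma \ref{count}, applied between the indices $j_3$ and $j_4$, we have $\PP(Q_{j_3}\in Y)\lessapprox r^{1/8}$. On each of these intervals,
\[\sup_Y|f|^2\le\frac1{|Y|}\int_Y|f|^2+2\int_Y|ff'|.\]
Summing over $Y$ gives
\begin{equation}\label{sieve}
|\hat\nu^+(\xi)|^2\le\EE|f(Q_{j_3})|^2\lessapprox(1+s)\int_I|f|\le(1+s)\|f\|_{L^2(I)}.
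\end{equation}

Let $\tilde\fv$ be an independent copy of $\fv$. Let $(p,q,\kappa)$ and $(\tilde p,\tilde q,\tilde\kappa)$ be the coordinates of $\fu\fv$ and $\fu\tilde\fv$. Then
\[\|f\|_{L^2(I)}^2=\EE_{\fv,\tilde\fv}\int_Ie^{i\zeta(\phi^+_{\fu\fv}(z)-\phi^+_{\fu\tilde\fv}(z))}\,dz.\]
The coordinate $p=\phi^-_{\fu\fv}(0)$ is governed by the \emph{end} of $\fv$: it lies in $\phi^-_{\fw_{j_2+1}\cdots\fw_{j_3}}(I)$. By Lemma \ref{count}, applied between $j_2$ and $j_3$ with $\tilde\fv$ fixed,
\[\PP\big(|p-\tilde p|\le r^{1/16}\big)\lessapprox r^{1/16}.\]
On this event we bound the integral by $1$. Outside it we have $|\zeta|\,\kappa\,|p-\tilde p|\gtrapprox s\,r^{-1/16}$, because $\kappa\approx r^{7/8}$, and Lemma \ref{vdc} shows that the integral is $\lessapprox s^{-1/2}r^{1/32}$. Thus $\|f\|^2_{L^2(I)}\lessapprox(1+s^{-1/2})\,r^{1/32}$, and \eqref{sieve} gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{ac}(b)}
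We have $P=\phi^-_{\fu'}(P_{j_1})$, and the derivative of $\phi^-_{\fu'}$ is $\approx r^{3/4}$. So if $\beta P$ lies in a given interval of length $r$, then $P_{j_1}$ lies in a given interval of length $\lessapprox r^{1/4}$. By Lemma \ref{count}, applied between $j_1$ and $j_4$, every interval of length $r$ has $\nu^-$-measure $\lessapprox r^{1/4}$. Consequently
\begin{equation}\label{energy}
\int_\R\frac{|\hat\nu^-(\xi)|^2}{1+s^2}\,d\xi=\frac\pi r\iint e^{-|y-y'|/r}\,d\nu^-(y)\,d\nu^-(y')\lessapprox r^{-3/4}.
\end{equation}

The function $\chi$ is smooth and $\int\Delta=0$, so $|\hat\Delta(\xi)|\le C\min(s,s^{-2})$. By Lemma \ref{decay},
\[(1+s^2)\,|\hat\Delta(\xi)|^2\,|\hat\nu^+(\xi)|^2\lessapprox r^{1/64}\qquad\text{for all }\xi.\]
With \eqref{energy} and Plancherel's formula, this gives $\|\Delta*\tilde\rho\|_{L^2}^2\lessapprox r^{1/64-3/4}$. The function $\Delta*\tilde\rho$ is supported in an interval of length $C\delta+2Nr\lessapprox r^{3/4}$. By the Cauchy--Schwarz inequality,
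\[\|\Delta*\tilde\rho\|_{L^1}\lessapprox r^{1/128}.\]
Together with \eqref{linear}, this proves \eqref{goal}.

Explicitly, there is a numerical constant $c$ such that for all large $T$,
\[\|\chi_{N^{-T}}*\rho-\chi_{N^{-T+1}}*\rho\|_{L^1}\le N^{-T(1/128-c\epsilon)}.\]
We now fix $\epsilon<1/100$ so that $c\epsilon<1/128$. Then the functions $\chi_{N^{-T}}*\rho$ converge in $L^1$. They also converge weakly to $\rho$, so $\rho$ is absolutely continuous. \qed

\begin{thebibliography}{CDFG}
\bibitem[ADZ]{ADZ} A. Avila, D. Damanik, Zhenghe Zhang, \emph{Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 330 (2014); arXiv:1304.0519.
\bibitem[BC]{BC} M. Benedicks, L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991).
\bibitem[Be]{Be} P. Berger, \emph{Abundance of non-uniformly hyperbolic H\'enon-like endomorphisms}, Ast\'erisque 410 (2019); arXiv:0903.1473.
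\bibitem[BIST]{BIST} J. Bellissard, B. Iochum, E. Scoppola, D. Testard, \emph{Spectral properties of one-dimensional quasi-crystals}, Comm. Math. Phys. 125 (1989).
\bibitem[CDFG]{CDFG} J. Chaika, D. Damanik, J. Fillman, P. Gohlke, \emph{Zero measure spectrum for multi-frequency Schr\"odinger operators}, J. Spectr. Theory 12 (2022); arXiv:2009.11946.
\bibitem[Da]{Da} D. Damanik, \emph{Strictly ergodic subshifts and associated operators}, Proc. Sympos. Pure Math. 76 (2007); arXiv:math/0509197.
\bibitem[DFLY]{DFLY} D. Damanik, J. Fillman, M. Lukic, W. Yessen, \emph{Characterizations of uniform hyperbolicity and spectra of CMV matrices}, Discrete Contin. Dyn. Syst. Ser. S 9 (2016).
\bibitem[DL06]{DL06} D. Damanik, D. Lenz, \emph{A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem}, Duke Math. J. 133 (2006).
\bibitem[DL07]{DL07} D. Damanik, D. Lenz, \emph{Uniform Szeg\H o cocycles over strictly ergodic subshifts}, J. Approx. Theory 144 (2007); arXiv:math/0512033.
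\bibitem[Fu]{Fu} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem[Gr]{Gr} C. Grillenberger, \emph{Constructions of strictly ergodic systems. I. Given entropy}, Z. Wahrsch. Verw. Gebiete 25 (1973).
\bibitem[Jo]{Jo} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986).
\bibitem[Ka]{Ka} R. Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27 (1980).
\bibitem[Ko]{Ko} S. Kotani, \emph{Jacobi matrices with random potentials taking finitely many values}, Rev. Math. Phys. 1 (1989).
\bibitem[Le]{Le} D. Lenz, \emph{Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals}, Comm. Math. Phys. 227 (2002).
\bibitem[LQ]{LQ} Q.-H. Liu, Y.-H. Qu, \emph{Uniform convergence of Schr\"odinger cocycles over simple Toeplitz subshift}, Ann. Henri Poincar\'e 12 (2011).
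\bibitem[QR]{QR} M. Queff\'elec, O. Ramar\'e, \emph{Analyse de Fourier des fractions continues \`a quotients restreints}, Enseign. Math. 49 (2003).
\bibitem[Sh]{Sh} P. Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. 24 (2014).
\bibitem[Si]{Si} B. Simon, \emph{Orthogonal polynomials on the unit circle. Part 2: Spectral theory}, Amer. Math. Soc. Colloq. Publ. 54 (2005).
\bibitem[Su]{Su} A. S\"ut\H o, \emph{Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian}, J. Statist. Phys. 56 (1989).
\bibitem[Wa]{Wa} P. Walters, \emph{Unique ergodicity and random matrix products}, Lecture Notes in Math. 1186 (1986).
\bibitem[Yo]{Yo} L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems 17 (1997).
\bibitem[Zh]{Zh} Zhiyuan Zhang, \emph{On the spectrums of ergodic Schr\"odinger operators with finitely valued potentials}, arXiv:1502.02317.
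\end{thebibliography}

\end{document}
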